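\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Sym}{\mathbf S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tr}{\triangleright}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ent}{\mathsf H}
\newcommand{\head}[1]{\medskip\noindent\textbf{\textit{#1}}}

\begin{document}

\title{Braids and permutations of exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
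E.~Artin and V.~Lin classified the transitive representations of the braid group $B_k$ in the symmetric group $\Sym(n)$ for $n\le 2k$. We pass to the range $n\le C^k$, where $C$ is an arbitrary constant and $k$ is large. We prove that every non-cyclic primitive representation in this range comes from the Hurwitz action on the $k$-tuples of elements of a rack with at most $C$ elements. More generally, every subgroup of index at most $C^k$ without short orbits on the strands lies between the commutator subgroup of the stabilizer of a tuple in a bounded rack and the stabilizer of this tuple up to automorphisms. As an application we find, for large $k$, the smallest primitive representation that is non-abelian on the pure braid group.
\end{abstract}

\maketitle

\section{Introduction}

A transitive homomorphism $B_k\to\Sym(n)$ describes a connected $n$-sheeted covering of the space of monic polynomials of degree $k$ without multiple roots. In other words, it describes an algebraic function of the coefficients that branches only along the discriminant. E.~Artin \cite{Art47} found all such homomorphisms for $n=k$. V.~Lin \cite{Lin04}, who was led to the question by algebraic equations with function coefficients, found them for $n\le 2k$, $k>6$.

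Lin's second subject, homomorphisms between braid groups, has since been taken much further \cite{CKM,DHMS}. For permutations, the later literature known to us deals mainly with the order of the image \cite{Kol23} and with computations for small $k$ \cite{MS05}. Yet the coverings that occur in algebraic geometry, such as the Hurwitz spaces of branched covers of a line, lie far beyond Lin's range: their degrees grow exponentially with $k$. We show that in the whole exponential range there is essentially nothing but Hurwitz spaces.

\subsection{Notation and some definitions}
We write $\#X$ for the cardinality of $X$, $\Sym(X)$ for its symmetric group and $G'$ for the commutator subgroup of $G$. Groups act on the left. A homomorphism to a symmetric group is \emph{cyclic}, \emph{transitive} or \emph{primitive} if its image is so. The canonical generators of $B_k$ are $\sigma_1,\dots,\sigma_{k-1}$, and $\mu\colon B_k\to\Sym(k)$ is the canonical epimorphism, with kernel $PB_k$.

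The numbers $1,\dots,k$ are called \emph{points}, and $[i,j]$, $(i,j]$ denote intervals of points. We write $I<J$ if every point of $I$ precedes every point of $J$, and $I\cup j$ for $I\cup\{j\}$. Inside a tuple, $a^l$ stands for $l$ consecutive entries equal to $a$.

\subsection{Racks and Hurwitz representations}
A \emph{rack} is a set $R$ with an operation $\tr$ such that all maps $\tau_a\colon c\mapsto a\tr c$ are bijective and $\tau_{a\tr c}=\tau_a\tau_c\tau_a^{-1}$. The \emph{Hurwitz action} of $B_k$ on $R^k$ (see \cite{Bri88}) is
\begin{equation}\label{eq:hur}
\sigma_i(\dots,a_i,a_{i+1},\dots)=(\dots,a_i\tr a_{i+1},\,a_i,\dots).
\end{equation}
A union of conjugacy classes of a finite group, with $a\tr c=aca^{-1}$, is a rack; it gives a classical Hurwitz space. We also need the \emph{trivial} racks, $a\tr c=c$, and the \emph{cyclic} racks $\Z/N$, $a\tr c=c+1$.

\begin{Definition}
Let the entries of $\varphi\in R^k$ generate the finite rack $R$. The group $\Aut R$ acts on $R^k$ entrywise and commutes with $B_k$. Let $[\varphi]$ be the class of $\varphi$ in $R^k/\Aut R$, and let $\St(\varphi)\subseteq\St[\varphi]$ be the stabilizers in $B_k$. The action of $B_k$ on the orbit of $[\varphi]$ is called a \emph{Hurwitz representation} of $R$.
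\end{Definition}

\subsection{Main results}
In Theorems A and B, $C\ge2$ is any real number and $k\ge k_0(C)$.

\begin{ThmA}
A non-cyclic primitive homomorphism $B_k\to\Sym(n)$ has degree $n\le C^k$ if and only if it is conjugate to a Hurwitz representation of a rack with at most $C$ elements. Up to conjugation, the number of such homomorphisms that do not factor through $\mu$ is bounded in terms of $C$ alone.
\end{ThmA}

This follows from a description of subgroups that need not be maximal.

\begin{ThmB}
Let $H\subseteq B_k$ be a subgroup of index at most $C^k$ such that every orbit of $\mu(H)$ has at least $k/C$ points. Then there are a rack $R$ with $\#R\le C^{C+1}$ and a generating tuple $\varphi\in R^k$ such that
$$
\St(\varphi)'\subseteq H\subseteq\St[\varphi].
$$
If $\mu(H)$ is transitive, then $\#R\le C$.
\end{ThmB}

Thus a covering of exponential degree over which the universal equation stays irreducible is squeezed between an abelian covering of a Hurwitz space and a quotient of that space by a group of bounded order.

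\begin{ThmC}
Let $k$ be large and $g=\lfloor(k-1)/2\rfloor$. The least degree of a primitive homomorphism $\psi\colon B_k\to\Sym(n)$ with non-abelian $\psi(PB_k)$ is $(3^{2g}-1)/2$. The homomorphism of this degree is unique up to conjugation.
\end{ThmC}

\begin{Remark}
a) By the congruence subgroup property \cite{DDH89,Asa01}, every subgroup of finite index in $B_k$ contains the kernel of the Hurwitz action on $G^k$ for some finite group $G$. There $G$ grows with the index. In Theorem B the rack is bounded independently of $k$, and it bounds $H$ from both sides.

b) Some condition on the orbits is needed. The braids preserving $\{1,2,3\}$ map onto $B_3$. The preimage of a point stabilizer in a large alternating quotient of $B_3$ contains no $\St(\varphi)'$ with bounded $R$.

c) The proof does not use the classification of finite simple groups. It does use an ultraproduct and gives no explicit $k_0(C)$, so it does not replace the theorems of \cite{Lin04} for any particular $k$.
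\end{Remark}

\subsection{Strategy and location of proofs}
The task is to read a tuple off an element $x$ of an abstract $B_k$-set. A set of equal entries of a tuple is recognized by an explicit group of braids that fixes the tuple. This makes sense for any $x$, and we call the resulting sets \emph{clusters} (Sec.~\ref{s:aux}).

\head{Entropy produces clusters.}
An exponential bound on the degree leaves a bounded amount of entropy for each strand and none for pairs of strands. In the limit this forces the law \eqref{eq:hur}, and clusters occur with positive probability (Sec.~\ref{s:ent}). The independence lemma used here is a commutative form of the braided de Finetti theorem of R.~Gohm and C.~K\"ostler \cite{GK09}.

\head{From almost all strands to all strands.}
We keep a few clusters aside as a palette and compare the other strands with them. Almost every set of strands permutes the colours of the palette. The random subproduct argument of \cite{BCFLS} then shows that every single strand does (Sec.~\ref{s:pal}).

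\head{Removing the palette.}
A ribbon of equally coloured strands of suitable width can travel without changing the other colours. This device is due to J.~Conway and R.~Parker (see the appendix of \cite{FV91}). We use it to extend the colouring to the whole $B_k$-set (Sec.~\ref{s:mark}) and to prove that it is unique, hence preserved by $H$ (Sec.~\ref{s:proofs}).

\section{Auxiliary results}\label{s:aux}

\subsection{Carrying and ribbons}
We draw $\sigma_i$ with the strand from $i$ to $i+1$ in front. By \eqref{eq:hur}, the entry attached to a strand changes only when the strand passes behind another one. It then changes by $\tau_a^{\pm1}$, where $a$ is the entry of the front strand.

A braid \emph{carries} $I$ to $J$ if it has a diagram in which the strands starting in $I$ end in $J$ and never pass behind another strand. This notion is compatible with products, inverses and passage to subsets of $I$. Any set can be carried to any other of the same size within any interval containing both. The braids carrying $I$ to itself form a group $\Gamma_I$, and $\Gamma_{[1,j]}$ is generated by the $\sigma_i$ with $i>j$.

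Hence, if $b$ carries $[1,j]$ to $I$, the embedding $B_j\ni w\mapsto w_I=bwb^{-1}$ does not depend on $b$. Its image $B_I$ commutes with $\Gamma_I$ and is supported in the interval spanned by $I$. For $I_1\subseteq I$ we have $B_{I_1}\subseteq B_I$. If an element of $B_I$ carries $I_1$ to $I_2$ as a braid on the strands $I$, then in $B_k$ it carries $I_1\cup A$ to $I_2\cup A$ for every set $A$ outside that interval.

We say that $b$ moves $I$ to $J$ \emph{as a ribbon} if $bw_Ib^{-1}=w_J$ for all $w$. If $b$ carries $I$ to $J$, then it moves $I$ as a ribbon, and $(b\varphi)|_J=\varphi|_I$ for all tuples $\varphi$.

Let $\cR_e\subset B_k$ consist of the braids in which the first $e$ strands run parallel, as a flat ribbon, and return to $[1,e]$. This group commutes with $B_e$. Deleting the ribbon gives a decomposition $\cR_e=F_e\rtimes B_{(e,k]}$. The kernel $F_e$ is generated by the braids $f_i\in B_{[1,e]\cup i}$, $e<i\le k$, obtained from $\sigma_1^2$ by replacing its first strand with the ribbon.

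For $\varphi\in R^k$ let $G(\varphi)\subseteq\Sym(R)$ be generated by the $\tau_{\varphi_i}$. This group, and the number of entries in each of its orbits, do not change under braids. The subrack generated by the entries is the union of their orbits. Whenever a finite rack $R$ is given, \emph{$e$ denotes a multiple of $(\#R)!$}. Then $\tau_a^e=1$ for all $a$, so that
\begin{equation}\label{eq:push}
f_i(a^e,\varphi_{e+1},\dots,\varphi_k)=((\varphi_i\tr a)^e,\varphi_{e+1},\dots,\varphi_k).
\end{equation}

\subsection{Two lemmas on Hurwitz orbits}

\begin{Lemma}\label{l:CP}
Let $\varphi$ have $k_Q$ entries in the orbit $Q$ of $G=G(\varphi)$. Let $\omega$ be a word that has at most $k_Q-e\#Q$ letters in each orbit $Q$ that it meets. Then some tuple $b\varphi$ begins with $\omega$.
\end{Lemma}

\begin{proof}
Suppose that an initial part of $\omega$ is in place and that the rest $\chi$ of the tuple satisfies $G(\chi)=G$. Let $c\in Q$ be the next letter. Some $a\in Q$ occurs in $\chi$ at least $e+1$ times. Carrying these entries to the left, we turn $\chi$ into $(a^e,\chi_1)$ with $G(\chi_1)=G$. By \eqref{eq:push} we can turn this into $(c^e,\chi_1)$, and continue.
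\end{proof}

Let $\mathcal O$ be a transitive $B_k$-set with an equivariant map $y\mapsto\varphi(y)\in R^k$. Let $Q$ be an orbit of the corresponding group $G$. A \emph{flag} is a pair $(y,I)$ such that $\#I=e$ and $\varphi(y)$ has a constant value $a\in Q$ on $I$. Its \emph{weight} is the number of entries of $\varphi(y)$ equal to $a$.

\begin{Lemma}\label{l:conn}
Let $K>e$, and let the tuples $\varphi(y)$ have at least $(2K+2)\#Q$ entries in $Q$. Then any two flags of weight at least $2K$ are connected by moves of the following kinds:
\begin{enumerate}
\item[(i)] $(y,I)\mapsto(by,J)$, where $b$ carries $I$ to $J$;
\item[(ii)] $(y,[1,e])\mapsto(cy,[1,e])$, where $c\in\cR_e$;
\item[(iii)] $(y,I)\mapsto(y,J)$, where both flags have the same value and weight at least $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
First take two such flags with the same $y$ and with different values. We may name the values $a,a'$ so that they occupy $K$-point sets $L<L'$. Carry $L\cup L'$ to $[1,K]\cup(k-K,k]$. In view of (i) and (iii), it suffices to connect $(y,I)$ and $(y,J)$ when $I=[1,e]$, $J=(k-e,k]$ and $\varphi(y)=(a^K,\dots,a'^K)$. The entries outside $I\cup J$ still generate $G$. By \eqref{eq:push}, a word $f$ in the $f_i$ with $i\le k-e$ changes the value on $I$ to $a'$. The flags $(y,I)$, $(fy,I)$, $(fy,J)$, $(y,J)$ are related by (ii), (iii), (i).

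For any $y$, some value in $Q$ occurs at least $2K+2$ times. Given $i$, take a flag $(y,I)$ with this value and with $i,i+1\notin I$. Move (i) connects it with $(\sigma_i^{\pm1}y,I)$, which has weight at least $2K$. Transitivity of $\mathcal O$ finishes the proof.
\end{proof}

\subsection{The groups $W_I$; clusters}
Fix $N\ge1$. Let $W_l\subseteq B_l$ be the stabilizer of the zero tuple in the cyclic rack $\Z/N$, and let $W_I\subseteq B_I$ be its copy, $\#I=l$. If $a\in R$ and $\tau_a^N(a)=a$, then $i\mapsto\tau_a^i(a)$ is a homomorphism of racks $\Z/N\to R$. Carrying $I$ to an initial interval, we see that
\begin{equation}\label{eq:const}
\text{if $\tau_a^N(a)=a$, then $W_I$ fixes every tuple equal to $a$ on $I$.}
\end{equation}
In particular, $W_I=W_l\cap B_I$ for $I\subseteq[1,l]$. Throughout the paper $m=40$.

\begin{Lemma}\label{l:W}
Let $\#I\ge m$.

{\rm a)} If $I_1,I_2\subset I$ and $\#I_1=\#I_2\le\#I-10$, then some element of $W_I'$ carries $I_1$ to $I_2$.

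{\rm b)} If $\#(I\cap J)\ge m$, then $W_I'$ and $W_J'$ generate $W'_{I\cup J}$.

{\rm c)} For a finite group $\Pi$, every homomorphism $W_I'\to\Pi$ is trivial if $\#I$ is large in terms of $\#\Pi$.
\end{Lemma}

\begin{proof}
For $l\ge3$ the group $B_l$ is transitive on $(\Z/N)^l$. Indeed, pure braids act by translations, among which are all sums of two distinct basis vectors, and $\sigma_1$ takes $0$ to a basis vector. Hence a braid carrying a $j$-point set to $[1,j]$, where $j\le l-3$, can be corrected by an element of $B_{(j,l]}$ so as to lie in $W_l$. It follows that $W_l$ carries any such set to any other.

Let $l\ge m$. Cut $[1,l]$ into intervals of $3$, $4$ or $5$ points, called blocks. For $a\in(\Z/N)^l$ choose $u_a$ with $u_a0=a$ as a product of braids of the blocks, each factor depending only on the restriction of $a$ to its block, with $u_0=1$. The Schreier generators $u_{\sigma_ia}^{-1}\sigma_iu_a$ of $W_l$ involve at most two adjacent blocks. So $W_l$ is generated by the elements $w_T$, where $w\in W_{10}$ and $T$ is an interval of $10$ points.

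Let $E$ be generated by the groups $W_L'$, where $L$ is an interval of $13$ points. The elements $w_T$ and $w_{T+1}$ are conjugate in some $W_L$. Therefore $w_Tw_{T_1}^{-1}\in E$ for all $T,T_1$. Taking $T_1$ disjoint from $L$, we get $w_TW_L'w_T^{-1}\subseteq E$, so $E$ is normal in $W_l$. The class of $w_T$ in $W_l/E$ does not depend on $T$, and braids of disjoint intervals commute. Thus
\begin{equation}\label{eq:local}
W_l'=E,\qquad W_l=W_{(l-10,l]}\,W_l'.
\end{equation}

a) It suffices to treat $I=[1,l]$ and $I_2=[1,j]$. Take an element of $W_l$ carrying $I_1$ to $I_2$ and correct it by an element of $W_{(l-10,l]}$.

b) By induction it suffices to treat $I=[1,l]\setminus j$ and $J=[1,l]\setminus i$ with $i<j$. Let $h$ move the strand $i$ to the point $1$ and the strand $j$ to the point $l$, behind the others. It conjugates $B_I,B_J,W_l$ to $B_{[1,l-1]},B_{[2,l]}$ and the stabilizer $\Sigma$ of $a=h0$. By \eqref{eq:local}, $\Sigma'$ is generated by the groups $(u_aW_Lu_a^{-1})'$. Each $u_aW_Lu_a^{-1}$ is supported in an interval of at most $21$ points. So it lies in $\Sigma\cap B_{[1,l-1]}=hW_Ih^{-1}$ or in $\Sigma\cap B_{[2,l]}=hW_Jh^{-1}$.

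c) For disjoint intervals $L,L_1,L_2$ of $13$ points and $v,w\in W_{13}$ we have
$$
[v_L,w_L]=[v_Lv_{L_1}^{-1},\,w_Lw_{L_2}^{-1}]\in W_l''.
$$
All $W_L'$ are conjugate in $W_l$, so $W_l'$ is perfect for $l\ge m$. If $\#I$ is large, there are $m$-point sets $A<A_1$ in $I$ such that the commuting groups $W_A'$ and $W_{A_1}'$ have the same image in $\Pi$. This image is abelian and perfect, hence trivial. By a) and b), the conjugates of $W_A'$ generate $W_I'$.
\end{proof}

\begin{Definition}
Let $x$ be an element of a $B_k$-set. A set $I$ is a \emph{cluster} of $x$ if $\#I\ge m$ and $W_I'$ fixes $x$. Two clusters are \emph{equivalent}, $I\sim J$, if $I\cup J$ is a cluster.
\end{Definition}

We use the next lemma constantly. In particular, it shows that $\sim$ is an equivalence relation.

\begin{Lemma}\label{l:cl}
{\rm a)} A subset of a cluster is a cluster if it has at least $m$ points. If $b$ moves $I$ to $J$ as a ribbon, then $I$ is a cluster of $x$ if and only if $J$ is a cluster of $bx$.

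{\rm b)} Two clusters with at least $m$ common points are equivalent.

{\rm c)} Let $I$ be a cluster and $A$ an $m$-point set with $A<I$ or $I<A$. If $A\cup j$ is a cluster for one $j\in I$, then $A\sim I$.

{\rm d)} Let $F\subseteq F_e$ be a subgroup containing $f_j$. Let $L\subseteq(e,k]$ be a cluster of every element of an orbit $Fx$, and let $i,j\in L$. Then $f_i$ acts on $Fx$ in the same way as $f_j$.
\end{Lemma}

\begin{proof}
a) is clear and b) is Lemma \ref{l:W}b). In c), an element of $W_I'$ carries $A\cup j$ to $A\cup i$ for any given $i\in I$, and b) applies. In d), some $h\in W_L'$ carries $j$ to $i$. Then $f_i=hf_jh^{-1}$, and $h$ fixes $Fx$ pointwise.
\end{proof}

\subsection{The stabilizer of a tuple}
Let $R$ be a finite rack such that $W_m'$ fixes all constant tuples in $R^m$. Fix $e\ge m$ and $K\ge2e$. For $\varphi\in R^k$ let $E(\varphi)$ be generated by the groups $b^{-1}W_I'b$, where $\#I\ge K$ and $b\varphi$ is constant on $I$. By Lemma \ref{l:W}b), this is a subgroup of $\St(\varphi)$, and it is clearly normal.

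\begin{Proposition}\label{p:gen}
Let $\varphi$ generate $R$, and let its number of entries in each orbit of $G(\varphi)$ be large in terms of $\#R$ and $K$. Then $\St(\varphi)'\subseteq E(\varphi)$.
\end{Proposition}

\begin{proof}
Call a word \emph{rich} if it contains every element of $R$ at least $6K$ times.

\head{Claim.} \emph{If $\chi\in R^l$ is rich on $(1,l]$, then $\St(\chi)\cap B_{(1,l]}$ maps onto $\St(\chi)/E(\chi)$.}

\smallskip
The claim is unaffected if we apply an element of $B_{(1,l]}$ to $\chi$. By Lemma \ref{l:CP} we may therefore assume that $\chi=(a^{2e},\chi_1)$, where $\chi_1$ contains every element of $R$ at least $2K+2$ times. Let $\mathcal O=B_l/E(\chi)$, with base point $y$, and let $Q$ be the orbit of $a$. Every set of at least $K$ equal entries is a cluster of the corresponding element of $\mathcal O$. So, by Lemma \ref{l:W}a), move (iii) is here a special case of move (i).

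Let $g\in\St(\chi)$. Lemma \ref{l:conn} connects $(gy,[1,e])$ with $(y,[1,e])$. Since $\Gamma_{[1,e]}\subset\cR_e$, we get $gy\in\cR_ey$. Write $gy=bfy$ with $b\in B_{(e,l]}$ and $f\in F_e$. By \eqref{eq:push}, both $b$ and $f$ fix $\chi$. By Lemma \ref{l:cl}d), we may take $f$ to be a word in the $f_i$ with $i>2e$, so that $f\in B_{[1,e]\cup(2e,l]}$. Some $h\in W_{2e}'\subseteq E(\chi)$ carries $[1,e]$ to $(e,2e]$. Then $b\,hfh^{-1}$ lies in $\St(\chi)\cap B_{(e,l]}$ and is congruent to $g$ modulo $E(\chi)$. This proves the claim.

\smallskip
By induction, $\St(\varphi)\cap B_I$ maps onto $\St(\varphi)/E(\varphi)$ whenever $\varphi$ is rich on a final interval $I$. The same holds for any interval $I$, since it can be carried to the end. By Lemma \ref{l:CP} we may assume that $\varphi$ is rich on two disjoint intervals. Then two commuting subgroups map onto the quotient, which is therefore abelian.
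\end{proof}

\section{Existence of clusters}\label{s:ent}

Fix $C$. Suppose that for infinitely many $k$ we are given a subgroup $H\subseteq B_k$ satisfying the hypotheses of Theorem B. Fix a non-principal ultrafilter on this set of $k$. To prove the theorem it suffices to prove its conclusion for almost all $k$, in the sense of the ultrafilter. From now on \emph{bounded} means bounded independently of $k$; the bound may depend on the sequence.

Let $X=B_k/H$, with the uniform measure. For an orbit $Z$ of $\mu(H)$ and $x=bH$ put $Z(x)=\mu(b)Z$. Let $\Omega$ be the ultraproduct of the sets $X$, with its Loeb probability measure \cite{Loe75}. A sequence of subsets of the sets $X$ defines an \emph{internal} subset of $\Omega$, whose measure is the limit of their measures. A sequence of braids defines a measure preserving transformation of $\Omega$. Sets of points may depend on $k$; such a set is \emph{unbounded} if its size tends to infinity.

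\begin{Proposition}\label{p:exist}
There is $N$ with the following property. For every orbit $Z$ of $\mu(H)$, a given set of $m+1$ points is, with positive probability, a cluster of $x\in\Omega$ contained in $Z(x)$.
\end{Proposition}

\subsection{Two families of $\sigma$-algebras}
We take $\sigma$-algebras modulo null sets. The conditional entropy $\Ent(\cA\mid\cB)$ is the supremum of $\Ent(\xi\mid\cB)$ over the finite-valued $\cA$-measurable functions $\xi$. It obeys the usual chain rule.

Let $h(l)$ be the mean of $\log\#(B_lx)$ over $X$, and put $\lambda=8\log C$. Choose an integer $l\in[0,k/2]$ that minimizes $h(l)-\lambda l$. Since $0\le h\le k\log C$, we have $l\ge\lfloor k/2\rfloor-k/8$. Moreover,
$$
h(l)-h(l-j)\le\lambda j\qquad(0\le j\le l).
$$
For the time being we use only the subgroup $B_l$, and renumber its strands by an interval of $\Z$ with $0$ in the middle. The group $B_\infty$ of finitely supported braids on $\Z$ then acts on $\Omega$. For a finite set $I\subset\Z$, let $\Gamma_I^l\subseteq B_l$ and $\Gamma_I\subseteq B_\infty$ consist of the braids carrying $I$ to itself.

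Let $\cA_I$ be generated by the internal sets that are unions of $\Gamma_I^l$-orbits. The group $\Gamma_I^l$ is conjugate to $B_{l-\#I}$. So on $X$ the entropy of the partition into $\Gamma_I^l$-orbits, given the partition into $B_l$-orbits, is $h(l)-h(l-\#I)$. Conditional expectations of bounded functions commute with ultralimits, and hence
\begin{equation}\label{eq:entA}
\Ent(\cA_I\mid\cA_\varnothing)\le\lambda\,\#I.
\end{equation}
Let $\cB_I\supseteq\cA_I$ consist of the $\Gamma_I$-invariant sets in $\bigvee_J\cA_J$. Both families increase with $I$, and $B_I$ preserves $\cA_I$ and $\cB_I$. A braid carrying $I$ to $J$ maps $\cA_I,\cB_I$ onto $\cA_J,\cB_J$, and these maps do not depend on the braid. So a $\cB_I$-measurable function has a well defined \emph{copy} in $\cB_J$.

\begin{Lemma}\label{l:ind}
{\rm a)} If $I\subseteq J<L$, then $\cB_J$ and $\cB_{I\cup L}$ are independent over $\cB_I$.

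{\rm b)} $\Ent(\cB_I\mid\cB_\varnothing)\le\lambda\,\#I$.
\end{Lemma}

\begin{proof}
a) Let $u\in L^2(\cB_{I\cup L})$ and let $u_t$ be its copy in $\cB_{I\cup(L+t)}$, $t\ge0$. It is obtained from $u$ by a braid supported to the right of $J$, so $\mathbf E(u_t\mid\cB_J)=\mathbf E(u\mid\cB_J)$. Each element of $\Gamma_I$ fixes $u_t$ for large $t$. Hence a weak limit point $\bar u$ of the $u_t$ is $\cB_I$-measurable, and $\mathbf E(u\mid\cB_J)=\bar u$.

b) Let $\xi$ be finite-valued and $\cB_{[1,j]}$-measurable, and let $\varepsilon>0$. For some $t$ we have $\Ent(\xi\mid\cA_{(-t,j+t]})\le\varepsilon$. Let $\xi_i$ be the copy of $\xi$ on $I_i=((i-1)j,ij]$, $1\le i\le s$. Carrying $(-t,j+t]$ to $(-t,0]\cup I_i\cup(sj,sj+t]$, we get $\Ent(\xi_i\mid\cA_{(-t,sj+t]})\le\varepsilon$. By a), the $\xi_i$ are independent over $\cB_\varnothing$. So \eqref{eq:entA} gives
$$
s\,\Ent(\xi\mid\cB_\varnothing)=\Ent(\xi_1,\dots,\xi_s\mid\cB_\varnothing)\le\lambda(sj+2t)+s\varepsilon.
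$$
Let $s\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The limit rack}
For a finite set $I$ of positive integers put $\cC_I=\bigvee_t\cB_{(-t,0]\cup I}$. The generators $\sigma_1,\sigma_2,\dots$ fix every set in $\cC_\varnothing$.

\begin{Lemma}\label{l:rack}
There are functions $\zeta_1,\zeta_2,\ldots\colon\Omega\to\mathbb R$ and a $\cC_\varnothing$-measurable family of countable racks $R_x\subset\mathbb R$, with probability measures $p_x$, such that:
\begin{enumerate}
\item[(i)] given $\cC_\varnothing$, each $\zeta_i$ has the law $p_x$, and every $\tau_a$ preserves $p_x$;
\item[(ii)] $\zeta=(\zeta_1,\dots,\zeta_M)$ satisfies $\zeta(wx)=w\zeta(x)$ for all $M$ and $w\in B_{[1,M]}$;
\item[(iii)] $\cC_{[1,M]}$ is generated by $\cC_\varnothing$ and $\zeta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $d_j=\Ent(\cB_{[1,j+1]}\mid\cB_{[1,j]})$. Lemma \ref{l:ind}a) gives
$$
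d_j\ge\Ent(\cB_{[1,j-1]\cup\{j+1\}}\mid\cB_{[1,j]})=d_{j-1}.
$$
By Lemma \ref{l:ind}b), $d_0+\dots+d_{j-1}\le\lambda j$. So the $d_j$ increase to a limit not exceeding $\lambda$. For $P=(-t,0]$, the algebras $\cB_{P\cup i}$, $1\le i\le M$, are independent over $\cB_P$. Therefore
$$
\Ent\Big(\cB_{P\cup[1,M]}\,\Big|\,\bigvee_{i=1}^M\cB_{P\cup i}\Big)=\sum_{i=0}^{M-1}(d_{t+i}-d_t)\longrightarrow0\qquad(t\to\infty).
$$
It follows that $\cC_{[1,M]}=\cC_1\vee\dots\vee\cC_M$. By martingale convergence, the $\cC_i$ are independent over $\cC_\varnothing$ and $\Ent(\cC_1\mid\cC_\varnothing)\le\lambda$.

Since this entropy is finite, $\cC_1$ is generated by $\cC_\varnothing$ and one real function $\zeta_1$, whose conditional law $p_x$ is almost surely purely atomic. Let $R_x$ be the set of atoms and $\zeta_i$ the copy of $\zeta_1$ in $\cC_i$. Then (iii) holds.

We have $\zeta_{i+1}(\sigma_ix)=\zeta_i(x)$, and $\zeta_j(\sigma_ix)=\zeta_j(x)$ for $j\ne i,i+1$. The function $\zeta_1(\sigma_1x)$ is $\cC_{[1,2]}$-measurable. So it equals $\zeta_1(x)\tr\zeta_2(x)$ for a $\cC_\varnothing$-measurable operation $\tr$ on $R_x$. Carrying $\{i,i+1\}$ to $\{1,2\}$, we obtain \eqref{eq:hur} for every $i\ge1$.

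As $\sigma_1$ preserves $p_x\times p_x$, each $\tau_a$ pushes $p_x$ forward to $p_x$. Going through the atoms in decreasing order of weight, we see that $\tau_a$ is a weight preserving bijection. The relation $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$ gives $\tau_{a\tr c}\tau_a=\tau_a\tau_c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exist}]
Put $\varepsilon=1/(8C)$. Choose an integer $D$ such that $p_x(\zeta_1(x))<1/D$ has probability at most $\varepsilon^2$, and put $N=D!$. There are at most $D$ atoms $a$ of weight at least $1/D$, and each satisfies $\tau_a^N(a)=a$.

Fix $M$. Number the $\Gamma^l_{[1,M]}$-orbits inside each $B_l$-orbit in decreasing order of size, and let $\nu(x)$ be the number of the orbit of $x$. The mean of $\log\nu$ is at most $\lambda M$, so $\nu$ is almost surely finite on $\Omega$. By Lemma \ref{l:rack}(iii), it is a function of $\cC_\varnothing$ and $\zeta$. Hence, almost surely, every $w\in B_{[1,M]}$ that fixes $\zeta(x)$ satisfies $wx\in\Gamma^l_{[1,M]}x$.

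Carry $[1,M]$ to the first $M$ strands and return to the original numbering. By \eqref{eq:const} and Markov's inequality, the following holds with probability at least $1-\varepsilon$ for $T=(M,l]$:
\begin{quote}
all but $\varepsilon M$ points of $[1,M]$ are covered by at most $D$ sets $I\subseteq[1,M]$ with $W_Ix\subseteq B_Tx$.
\end{quote}
The same holds for $T_1=(l,2l-M]$, since some braid carries $[1,M]\cup T$ to $[1,M]\cup T_1$.

Suppose that $I$ has the stated property for both $T$ and $T_1$, and let $v,w\in W_I$. There are $b\in B_T$ and $b_1\in B_{T_1}$ such that $vb$ and $wb_1$ fix $x$. The groups $B_M,B_T,B_{T_1}$ commute with one another, so $[v,w]=[vb,wb_1]$ fixes $x$.

The set $Z(x)$ is a uniformly distributed subset of a fixed size, at least $k/C$. For large $M$ it meets $[1,M]$ in at least $M/(2C)$ points with probability at least $1-\varepsilon$. Thus, with positive probability, at least $M/(4C)$ points of $Z(x)\cap[1,M]$ are covered by $D^2$ sets $I$ with $W_I'x=x$. For $M>4CD^2m$ this gives a cluster of $m+1$ points in $Z(x)\cap[1,M]$. Finally, all $(m+1)$-point sets are equally likely to be clusters contained in $Z(x)$.
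\end{proof}

\section{Palettes and the rack law}\label{s:pal}

We fix $N$ as in Proposition \ref{p:exist}. In this section and the next we also fix an orbit $Z$.

\subsection{Densities and palettes}
Let $A$ be an $m$-point set and $J$ a set disjoint from $A$. Let $\rho_J(A)(x)$ be the proportion of those $j\in J$ for which $A\cup j$ is a cluster of $x$. For $j\ne j'$, both $A\cup j$ and $A\cup j'$ are clusters exactly when their union is. The probability that a set is a cluster depends only on its size. Expanding the square, we find that on $X$
$$
\mathbf E\,(\rho_J(A)-\rho_L(A))^2\le1/\#J+1/\#L.
$$
So on $\Omega$ the functions $\rho_J(A)$ and $\rho_L(A)$ agree almost surely for any unbounded $J,L$. We denote them by $\rho(A)$.

A \emph{palette} of $x$ is a sequence $\bA=(A_1<\dots<A_r)$ of pairwise inequivalent clusters of $m$ points; we also write $\bA$ for their union. It is \emph{dense} if $A_r\subseteq Z(x)$ and $\rho(A_s)>\delta$ for all $s$. Here $\delta>0$ is chosen so that dense palettes with $r=1$ have positive probability, which Proposition \ref{p:exist} allows.

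We consider only positions of $\bA$ with unboundedly many points to the left. The probability that $\bA$ is a dense palette then depends only on $r$. By Lemma \ref{l:cl}c), for a point $j<\bA$ at most one of the sets $j\cup A_s$ is a cluster. Hence this probability is zero for $r>1/\delta$. \emph{We fix the largest $r$ for which it is positive}, and put $S=\{1,\dots,r\}$.

Divide the last $3rm$ points into consecutive parts $\bA^1<\bA^2<\bA^3$, where $\bA^i=(A_1^i,\dots,A_r^i)$. Let $U$ be the interval of the remaining points. If $\bA^3$ is a palette, we give a point $j<\bA^3$ the \emph{mark} $s\in S$ when $j\cup A_s^3$ is a cluster. If there is no such $s$, the point is \emph{unmarked}, and we write $*$ for its mark. Let $Y\subseteq X$ be the set where $\bA^3$ is a palette and $A_s^1\sim A_s^2\sim A_s^3$ for all $s$. It is invariant under $B_U$.

\begin{Lemma}\label{l:Y}
With positive probability, $x\in Y$ and $\bA^3$ is dense.
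\end{Lemma}

\begin{proof}
Take unbounded intervals $J_0<J_1<\dots<J_{2rm}$ in $U$. For some $\delta_1>\delta$ the following internal event has positive probability: $\bA^3$ is a palette, $A_r^3\subseteq Z(x)$, and every mark in $S$ has density at least $\delta_1$ in every $J_i$. On this event, a proportion at least $\delta^{2rm}$ of the sequences in $J_1\times\dots\times J_{2rm}$ have the marks required of $\bA^1\cup\bA^2$. So some fixed sequence has them on a subevent of positive probability. Carry it to $\bA^1\cup\bA^2$ by a braid supported between $J_0$ and $\bA^3$.
\end{proof}

\subsection{Regular sets}
For $J<L$, the \emph{passage of $J$ over $L$} is the element of $B_{J\cup L}$ in which the strands of $J$ move to the right in front of those of $L$, with no other crossings. It carries $J$ to its new place and moves $L$ as a ribbon. A set of strands keeps its name after it has been moved.

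Suppose that $\bA^3$ is a palette and $A_s^2\sim A_s^3$ for all $s$. A set $J<\bA^2$ is \emph{regular} if, after the passage of $J$ over $\bA^2$, each $A_s^2$ is equivalent to some $A_t^3$. The $A_s^2$ remain inequivalent, so $t=\pi_J(s)$ for a permutation $\pi_J$ of $S$. We put $\pi_J(*)=*$. Regularity and $\pi_J$ are preserved when $J\cup\bA^2\cup\bA^3$ is carried to another position.

\begin{Lemma}\label{l:reg}
{\rm a)} Let $J<L<\bA^2$. If $J$ is regular, its passage over $L$ applies $\pi_J$ to the mark of each strand of $L$. Conversely, $J$ is regular if for every $s\in S$ some strand of $L$ with mark $s$ remains marked after the passage.

{\rm b)} Let $x\in Y$ and let $J_1<J_2$ be subsets of $U$. If two of the sets $J_1$, $J_2$, $J_1\cup J_2$ are regular, then so is the third, and $\pi_{J_1\cup J_2}=\pi_{J_1}\pi_{J_2}$.
\end{Lemma}

\begin{proof}
a) After passing over $L$, let $J$ go on over $\bA^2$. This causes no further change in the marks of $L$. Altogether $L\cup\bA^2$ has moved as a ribbon. So for $j\in L$ the set $j\cup A_s^2$ is now a cluster exactly when the old mark of $j$ was $s$. This gives the first assertion. If such a strand now has mark $t$, then $A_s^2\sim A_t^3$ by Lemma \ref{l:cl}c). This gives the second.

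b) Pass $J_2$ over $\bA^1$, and then pass $J_1$ over $\bA^1$. The $A_s^1$ remain inequivalent clusters, so whenever all their strands are marked, all marks occur among them. By a), $J_2$ is regular exactly when this happens after the first step, and $J_1\cup J_2$ is regular exactly when it happens after the second. The first step affects neither the regularity of $J_1$ nor $\pi_{J_1}$. It remains to apply a) to the second step.
\end{proof}

\begin{Proposition}\label{p:reg}
For almost all $k$ there is $x\in Y$ such that $A_r^3\subseteq Z(x)$, each mark in $S$ occurs at least $\delta k$ times in $U$, and every point of $U$ is regular.
\end{Proposition}

\begin{proof}
Let $J\subset U$ and $k/3\le\#J\le2k/3$. We claim that the following event has probability zero: $\bA^3$ is a dense palette, $A_s^2\sim A_s^3$ for all $s$, and $J$ is not regular.

If we measure densities on $J$, the event is preserved when $J\cup\bA^2\cup\bA^3$ is carried elsewhere. So we may assume that $J$ is an initial interval. Let $L$ be the unbounded interval between $J$ and $\bA^2$, and let $g$ be the passage of $J$ over $L\cup\bA^2$. Since $g$ carries $J\cup\bA^3$, the palette $\bA^3$ is dense for $gx$. Since $g$ moves $L\cup\bA^2$ as a ribbon, each $A_s^2$ has density greater than $\delta$ for $gx$. If one of them were equivalent to no $A_t^3$, then $gx$ would have a dense palette of length $r+1$. As $g$ preserves the measure, the choice of $r$ proves the claim.

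By Lemma \ref{l:Y}, for some $\delta_1>\delta$ the following set $Y_1$ has measure bounded away from zero: it consists of those $x\in Y$ for which $A_r^3\subseteq Z(x)$ and each mark in $S$ occurs at least $\delta_1k$ times in $U$. Apply the claim to the worst $J$ for each $k$. We find that the measure of $\{x\in Y_1: J\text{ is not regular}\}$ tends to zero uniformly in $J$. Nearly all subsets of $U$ have size between $k/3$ and $2k/3$. Hence there is $x\in Y_1$ for which more than half of all subsets of $U$ are regular.

Suppose that some point is not regular for this $x$, and let $i$ be the last one. Let $J_1<i<J_2$. By Lemma \ref{l:reg}b), $J_2$ is regular. If both $J_1\cup J_2$ and $J_1\cup i\cup J_2$ were regular, so would be $J_1$, $J_1\cup i$, and finally $i$. Thus at most half of the subsets are regular, a contradiction.
\end{proof}

\subsection{The rack law}
For a finite set $S$, let $\widehat S$ be the rack $\Sym(S)\times(S\cup\{*\})$ with the operation
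$$
(\pi,s)\tr(\pi',s')=(\pi\pi'\pi^{-1},\pi(s')).
$$
We call $s$ the mark of $(\pi,s)$. If all points of $U$ are regular for $x\in Y$, let $\varphi(x)\in\widehat S^{\,U}$ list their permutations and marks.

\begin{Lemma}\label{l:law}
In this case all points of $U$ are regular for $bx$, and $\varphi(bx)=b\varphi(x)$, for every $b\in B_U$.
\end{Lemma}

\begin{proof}
Since $X$ is finite, it suffices to take $b=\sigma_i$. This braid carries $i$ to $i+1$ and fixes the points other than $i,i+1$. It slides along the pair $\{i,i+1\}$ during the passage of that pair over $\bA^2$. So the pair stays regular, with the permutation $\pi_i\pi_{i+1}$. By Lemma \ref{l:reg}b), the point $i$ is regular for $\sigma_ix$, with the permutation $\pi_i\pi_{i+1}\pi_i^{-1}$. Its mark is given by Lemma \ref{l:reg}a).
\end{proof}

\section{Extension to the whole braid group}\label{s:mark}

\begin{Definition}
A \emph{marking} of $x\in X$, with \emph{threshold} $K\ge m$, is a tuple $\varphi\in\widehat S^{\,k}$ with the following property. For every $b\in B_k$ and $s\in S$, if at least $K$ entries of $b\varphi$ have mark $s$, then their points form a maximal cluster of $bx$.

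The \emph{support} of $\varphi$ is the set of points whose mark is not $*$. The marking is \emph{transitive} if its permutations generate a transitive subgroup of $\Sym(S)$.
\end{Definition}

If $\varphi$ is a marking of $x$, then $b\varphi$ is a marking of $bx$. We also get a marking if we restrict all the permutations to one of their orbits and replace the marks outside this orbit by $*$.

\begin{Proposition}\label{p:mark}
For almost all $k$, every $x\in X$ has a transitive marking with a bounded set of marks and a bounded threshold, whose support meets $Z(x)$ and has at least $\delta k$ points.
\end{Proposition}

\begin{proof}
It suffices to treat one $x$. Start with the one given by Proposition \ref{p:reg}, and put $\varphi=\varphi(x)$ and $G=G(\varphi)$. Let $e\ge m$ be a fixed multiple of $N\cdot(\#\widehat S)!$.

The points of $U$ with mark $s$ form a cluster $I$. By Lemma \ref{l:law}, $W_I'$ fixes $\varphi$. By Lemma \ref{l:W}a), $\varphi$ then has a constant value $a_s$ on $I$. Using Lemma \ref{l:CP}, replace $x$ by an element of $B_Ux$ whose tuple begins with $4e$ entries $a_r$, followed by $m$ copies of each element of $\bigcup_sGa_s$. The same argument now shows that an element of this union is determined by its mark. Thus the set $\{a_1,\dots,a_r\}$ is $G$-invariant. Also, $W_m'$ fixes the constant tuples with these values.

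Extend $\varphi$ to all $k$ points by giving it the value $a_s$ on $A_s^1\cup A_s^2\cup A_s^3$. Let $y=(x,\varphi)$, let $\mathcal O$ be its orbit in $X\times\widehat S^{\,k}$, and let $Q=Ga_r$. Call a flag $((x_1,\varphi_1),I)$ \emph{correct} if for all $j\notin I$
\begin{equation}\label{eq:test}
I\cup j\text{ is a cluster of }x_1\quad\Longleftrightarrow\quad\varphi_1\text{ is constant on }I\cup j.
\end{equation}
Call a flag $(z,I)$ \emph{stable} if $(cbz,[1,e])$ is correct for all $c\in\cR_e$, where $b$ carries $I$ to $[1,e]$. This does not depend on $b$, and stability is preserved by moves (i) and (ii) of Lemma \ref{l:conn}.

\head{Claim 1.} \emph{The flag $(y,[1,e])$ is stable.}

\smallskip
Let $F\subset B_U$ be generated by the $f_i$ with $i\in U$. For $z\in Fy$, Lemma \ref{l:law} shows that $[1,e]\sim A_s^3$, where $a_s$ is the value of the flag $(z,[1,e])$. For $j<\bA^3$, both sides of \eqref{eq:test} say that $j$ has mark $s$. For $j\in A_t^3$, both say that $t=s$, by Lemma \ref{l:cl}c). So $(z,[1,e])$ is correct.

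By \eqref{eq:push}, the points of $(e,k]$ with value $a_t$ are the same for all $z\in Fy$. They form a cluster of each such $z$, and some of them lie in $U$. So by Lemma \ref{l:cl}d) every $f_i$ with $i\notin U$ acts on $Fy$ as some $f_j$ with $j\in U$. Hence $F_ey=Fy$.

Now let $c\in\cR_e$. We have to check \eqref{eq:test} for $(cy,[1,e])$ and a point $j$. Multiplying $c$ by an element of $B_{(e,k]}$, we may assume that $j=e+1$. Let the strand of $c$ that ends at $e+1$ start at $i$, and let $b\in B_{(e,k]}$ carry $i$ to $e+1$. Delete the ribbon from $cb^{-1}$ and insert it again parallel to the strand $e+1$. We get a braid $c_1\in\cR_{e+1}\subset\cR_e$ with $c=c_1bf$ for some $f\in F_e$.

The braid $c_1$ commutes with $B_{e+1}$ and changes the first $e+1$ entries of any tuple by a common permutation. So it affects neither side of \eqref{eq:test}. We are reduced to \eqref{eq:test} for $(fy,[1,e])$ and the point $i$, which holds because $fy\in Fy$.

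\head{Claim 2.} \emph{A stable flag $(z,I)$ is correct.}

\smallskip
Let $j\notin I$. By move (i) we may assume that $I\cup j=[1,e+1]$. Let $b\in B_{e+1}$ carry $I$ to $[1,e]$. In the cyclic rack $\Z/e$ it takes the zero tuple to $(0,\dots,0,t)$ for some $t$. So $v=f_{e+1}^{\,t}b$ takes the zero tuple to $(t,\dots,t)$, and therefore permutes the constant tuples of $\Z/e$. Since $N$ divides $e$, the braid $v$ normalizes $W_{e+1}$. The homomorphisms $\Z/e\to\widehat S$, $i\mapsto\tau_a^i(a)$, show that $v$ also permutes the constant tuples in $\widehat S^{\,e+1}$. So $v$ affects neither side of \eqref{eq:test}. The flag $(vz,[1,e])$ is correct by stability, and the claim follows.

\medskip
Let $(z,I)$ be stable and of weight at least $2e$. By Claim 2, the points that have its value form a cluster $L$ of both components of $z$. An element of $W_L'$ fixes $z$ and carries $I$ to any given $e$-point subset of $L$. So move (iii), with $K=2e$, also preserves stability.

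By Claim 1 and Lemma \ref{l:conn}, all flags of weight at least $4e$ are stable, hence correct. Thus the restriction of $\varphi$ to the orbit of the mark $r$ is a transitive marking with threshold $4e$. Its support has at least $\delta k$ points and contains $A_r^3\subseteq Z(x)$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Uniqueness of markings}
A bijection $\theta\colon S\to S_1$ induces an isomorphism $\widehat S\to\widehat S_1$, which we apply to tuples entrywise.

\begin{Lemma}\label{l:uniq}
Let $\varphi,\varphi_1$ be transitive markings of $x$, with sets of marks $S,S_1$ and threshold $K$. If the intersection of their supports is large in terms of $\#S$, $\#S_1$ and $K$, then $\varphi_1=\theta\varphi$ for a bijection $\theta\colon S\to S_1$.
\end{Lemma}

\begin{proof}
Consider the tuple $\chi=(\varphi,\varphi_1)$ in the rack $\widehat S\times\widehat S_1$. Some orbit $Q$ of $G(\chi)$ contains many of the entries that are marked in both coordinates. By Lemma \ref{l:CP}, some $b\chi$ contains each element of $Q$ at least $K$ times. The pairs of marks occurring in $Q$ form an invariant set $\Theta\subseteq S\times S_1$, which projects onto both factors.

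Let $(s,s_1)\in\Theta$. The points with mark $s$ in $b\varphi$ and the points with mark $s_1$ in $b\varphi_1$ form two maximal clusters of $bx$. They have at least $m$ common points, so they coincide. Hence $\Theta$ is the graph of a bijection $\theta$, which takes the marks of $b\varphi$ to those of $b\varphi_1$. Since $\Theta$ is invariant, $\theta$ also matches the permutations. Thus $b\varphi_1=\theta b\varphi$.
\end{proof}

\subsection{Proof of Theorem B}
Let $x\in X$ be the coset $H$. There are at most $C$ orbits of $\mu(H)$. For each of them take the marking of $x$ given by Proposition \ref{p:mark}, together with all its images under $H$. The supports of these markings cover all points, and their sizes are at least a fixed positive multiple of $k$.

By Lemma \ref{l:uniq}, distinct supports have bounded intersection. So there are boundedly many supports. The points lying in two of them form an $H$-invariant set of bounded size. This set is empty, because the orbits of $\mu(H)$ are long. Thus the supports form a partition.

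Choose one marking for each support, and let $R$ be the disjoint union of their sets of marks. Together they give a marking $\varphi\in\widehat R^{\,k}$ of $x$ in which all points are marked. By Lemma \ref{l:uniq}, for each $h\in H$ we have $h\varphi=\theta_h\varphi$ with $\theta_h\in\Sym(R)$. The permutation $\theta_h$ is unique, since each orbit in $R$ contains a mark of $\varphi$. So $h\mapsto\theta_h^{-1}$ is a homomorphism to a group of bounded order.

By Lemma \ref{l:W}c), there is a bounded $K_1$, not less than the threshold, such that $W_I'$ fixes $b\varphi$ whenever $I$ is a cluster of $bx$ with at least $K_1$ points. By Lemma \ref{l:W}a), $b\varphi$ is then constant on $I$. For each support choose an orbit of $G(\varphi)$ in $\widehat R$ that contains unboundedly many of its entries. By Lemma \ref{l:CP}, some $b\varphi$ contains every element of these orbits at least $K_1$ times. In this tuple, entries with equal marks are equal.

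Consequently, taking the mark is a bijection from the subrack generated by $\varphi$ onto $R$. We use it to regard $R$ as a rack and $\varphi$ as a generating tuple in $R^k$. Each $\theta_h$ is then an automorphism of $R$, so $H\subseteq\St[\varphi]$.

We have also shown that $W_m'$ fixes the constant tuples in $R^m$. Since $\varphi$ is a marking, $E(\varphi)\subseteq H$ for a sufficiently large bounded $K$. Proposition \ref{p:gen} gives $\St(\varphi)'\subseteq H$.

It remains to estimate $\#R$. Let $Q$ be an orbit of $G(\varphi)$, let $R_0=\bigcup_h\theta_hQ$, and let $k_1$ be the number of entries of $\varphi$ in $R_0$. Their points form an $H$-invariant set, so $k_1\ge k/C$. All orbits of $G(\varphi)$ in $R_0$ have the same size and the same number of entries. Counting the words allowed by Lemma \ref{l:CP}, we get
$$
k^{-O(1)}(\#R_0)^{k_1}\le\#(B_k\varphi)\le\#\Aut R\cdot[B_k:H]\le O(1)\,C^k.
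$$
Since $\#R_0$ is an integer, for large $k$ this gives $\#R_0\le C^C$, and $\#R_0\le C$ if $k_1=k$. There are at most $C$ sets $R_0$, and only one if $\mu(H)$ is transitive. \qed

\subsection{Proof of Theorem A}
A Hurwitz representation of $R$ has degree at most $(\#R)^k$. Conversely, let $H$ be a point stabilizer of a non-cyclic primitive homomorphism of degree at most $C^k$. It is a maximal subgroup, and it does not contain $B_k'$.

If $\mu(H)$ preserves a proper non-empty set of points, let $\varphi$ be its characteristic function, with values in the trivial rack $\{0,1\}$. Then $H\subseteq\St[\varphi]\ne B_k$, so $H=\St[\varphi]$.

Otherwise take $R$ and $\varphi$ from Theorem B, so that $\#R\le C$. We use two facts from \cite[Sec.~1]{Lin04}: for $k>4$ the group $B_k'$ is perfect, and every homomorphism $B_k\to\Sym(n)$ with $n<k$ is cyclic. If $\St[\varphi]=B_k$, then $\St(\varphi)$ is the kernel of a homomorphism $B_k\to\Aut R$. Hence $B_k'\subseteq\St(\varphi)$ and $B_k'=B_k''\subseteq H$, which is impossible. So again $H=\St[\varphi]$.

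If the homomorphism does not factor through $\mu$, then $\mu(H)=\Sym(k)$ by maximality. The orbits of $G(\varphi)$ define an $H$-invariant partition of the points into at most $C$ parts. So $G(\varphi)$ is transitive on $R$. Fix $a\in R$ and put $e=(\#R)!$. By Lemma \ref{l:CP}, the orbit of $\varphi$ contains a tuple in which all but the last $e\#R$ entries equal $a$. The number of such racks and tuples is bounded in terms of $C$. \qed

\subsection{Proof of Theorem C}
Let $\psi$ be primitive, of degree at most $3^k$, with non-abelian $\psi(PB_k)$. By Theorem A and its proof, it is a Hurwitz representation of a rack $R$ with $2$ or $3$ elements on which $G(\varphi)$ is transitive.

The map $a\mapsto a\tr a$ commutes with $G(\varphi)$. So it is either a cycle of length $\#R$ or the identity. In the first case $R$ is a cyclic rack, because $\tau_{a\tr a}=\tau_a$. Then $PB_k$ acts by translations, which is excluded. In the second case $\#R=3$ and $\tau_a$ is the transposition fixing $a$. That is, $R=\mathbb F_3$ with $a\tr c=2a-c$.

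For this rack $\Aut R$ is the affine group. So the classes of generating tuples form the projective space $\mathbb P(V)$, where $V$ is $\mathbb F_3^k$ modulo the constants. Let $v_1,\dots,v_k$ be the images of the basis vectors, and put $c_i=v_i+v_{i+1}$. Then $\sigma_ic_{i\pm1}=c_{i\pm1}\mp c_i$, and $\sigma_i$ fixes the other $c_j$. The vectors $c_1,\dots,c_{2g}$ form a basis of an invariant subspace $V_0$. On it $B_{2g+1}$ acts by the Burau representation at $t=-1$, reduced modulo $3$. The image of the integral representation contains the level $2$ subgroup of $\mathrm{Sp}_{2g}(\Z)$ \cite{AC79}, so the image modulo $3$ is $\mathrm{Sp}_{2g}(\mathbb F_3)$.

Hence $B_k$ acts primitively on the $(3^{2g}-1)/2$ points of $\mathbb P(V_0)$. The image of $PB_{2g+1}$ is a non-trivial normal subgroup of the simple group $\mathrm{PSp}_{2g}(\mathbb F_3)$, so it is non-abelian. For $k=2g+1$ we have $V=V_0$, and we are done.

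For $k=2g+2$ the rest of $\mathbb P(V)$ is the affine space $v_k+V_0$. The group $B_{2g+1}$ fixes $v_k$ and is transitive on the other points of this space, while $\sigma_{k-1}$ moves $v_k$. So it is a single orbit, of the larger size $3^{2g}$. \qed

\end{document}
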